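\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{convention}{Convention}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\zz}{\mathfrak z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Pinching and H\"older equivalence in rank one]{Rank one symmetric spaces are not optimally pinched}
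\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nonreal rank one symmetric spaces of noncompact type (ROSSONCTs) have sectional curvature between $-4$ and $-1$. Gromov and Pansu asked whether a simply connected manifold quasi-isometric to one of them can be better pinched. We show that it can, in every case. Complex hyperbolic space is bi-Lipschitz to manifolds with curvature between $-9/4-\eps$ and $-1$, and for the complex hyperbolic plane the constant $9/4$ is optimal. The same construction gives, for each $\alpha<2/3$, a locally $\alpha$-H\"older homeomorphism from $\R^3$ onto the Heisenberg group. This disproves Gromov's H\"older conjecture and shows that his upper bound $2/3$ is sharp.
\end{abstract}

\maketitle

\section{Introduction}

In real hyperbolic space, the boundary map induced by a type-preserving isomorphism of geometrically finite groups is quasisymmetric \cite{Tukia}. Das, Simmons, and Urba\'nski \cite[\S4]{DSU} found that this breaks down in the other rank one symmetric spaces of noncompact type (ROSSONCTs). They traced the failure to a factor of two: a horosphere is a nilpotent group whose center is contracted twice as fast as the remaining directions. The same factor makes the curvature range over $[-4,-1]$.

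Can this factor be read from the quasisymmetric structure of the boundary alone, with no group acting? Two questions of Gromov and Pansu make this precise. In this paper we answer both in the negative, and we show that for the complex hyperbolic plane the correct number is $3/2$.

\begin{convention}
We write $A\lesssim B$ if $A\leq CB$ for a constant $C>0$, and $A\asymp B$ if $A\lesssim B\lesssim A$. In Section \ref{sectionproof}, implied constants never depend on the point or on the integer $k$.
\end{convention}

\begin{convention}
A proof inside another proof ends with $\triangleleft$.
\end{convention}

\begin{convention}
Throughout, $X=\HH_\F^n$ is a ROSSONCT over the complex numbers, the quaternions, or the octonions, with $n\geq2$ and with curvature in $[-4,-1]$. The associated nilpotent group is $N$, and $d_c$ is its Carnot--Carath\'eodory metric. Hausdorff dimension is denoted $\HD$.
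\end{convention}

\subsection{Pinching and H\"older equivalence}

\begin{definition}
The \emph{optimal pinching} $b(X)$ is the infimum of all $b\geq1$ such that $X$ is quasi-isometric to a complete simply connected Riemannian manifold with $-b^2\leq\sec\leq-1$. The \emph{H\"older exponent} $\alpha(N)$ is the supremum of all $\alpha$ such that there is a locally $\alpha$-H\"older homeomorphism $\R^{\dim N}\to(N,d_c)$.
\end{definition}

Identity maps show that $b(X)\leq2$ and $\alpha(N)\geq1/2$. The pinching problem asks whether $b(X)=2$ \cite{Gromov93,Pansu89,Pansu08}. Gromov's H\"older conjecture asserts that $\alpha(N)=1/2$ for the Heisenberg groups \cite{Gromov96}. Both are surveyed in \cite{PansuSurvey}.

In the presence of a group the factor two is rigid. A closed complex hyperbolic manifold has no strictly quarter-pinched metric \cite{Hernandez,YauZheng}, and a lattice of $N$ is never the fundamental group of a complete strictly quarter-pinched negatively curved manifold \cite{BK}. Without a group, Pansu bounded $b(X)$ from below using conformal dimension \cite{Pansu89}. Using $L^p$-cohomology, he proved that quarter pinching is optimal for the homogeneous spaces obtained by keeping the two contraction rates but making $N$ abelian \cite{Pansu08}. The same method gives
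\begin{equation}\label{lower}
b(\HH_\C^n)\geq\frac{n+1}{n}
\end{equation}
(see the Appendix).\footnote{We recall that the equality $b(\HH_\C^2)=2$ was at one time announced in unpublished notes of Pansu on cup products in $L^p$-cohomology. As far as we know that argument was never published, and the question was later posed again as open.}

For the three-dimensional Heisenberg group, Gromov proved $\alpha(N)\leq2/3$ \cite{Gromov96}. The closest predecessor of our results is the work of Wenger and Young \cite{WY}. For each $\alpha<2/3$ they construct proper $\alpha$-H\"older maps $\R^3\to N$ of degree one, which are far from injective. We know of no earlier improvement on either of the two trivial bounds.

\subsection{Main results}

\begin{theorem}[Pinching]\label{theorempinching}
There exist $b<2$ and a smooth Riemannian metric on $X$, bi-Lipschitz equivalent to the symmetric metric, such that
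\[
-b^2\leq\sec\leq-1.
\]
If $X=\HH_\C^n$ and $\eps>0$, then one can take $b=3/2+\eps$, and arrange that the boundary of the new metric has Hausdorff dimension at most $\HD(\partial X)+\eps$.
\end{theorem}

Together with \eqref{lower}, this determines the optimal pinching in the first case.

\begin{corollary}
$b(\HH_\C^2)=3/2$.
\end{corollary}

\begin{remark}
The rigidity theorems of \cite{Hamenstadt,Bourdon,Xie,DSU} say that a lattice action whose limit set has the least possible dimension preserves a copy of $X$. Theorem \ref{theorempinching} shows that without the lattice, the dimension can be nearly minimal while the curvature stays everywhere far from that of $X$.
\end{remark}

\begin{theorem}[H\"older equivalence]\label{theoremholder}
We have $\alpha(N)>1/2$. If $N$ is a Heisenberg group, i.e.\ if $\F=\C$, then $\alpha(N)\geq2/3$. In particular $\alpha(N)=2/3$ for the three-dimensional Heisenberg group.
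\end{theorem}

Both theorems come from one dynamical statement. The dilation $\delta_K$ of $N$ has eigenvalues $K$ and $K^2$, and a bounded perturbation can bring its expansion rates closer together. The words ``tame'' and ``uniform'' below express that all derivatives are bounded; see Definition \ref{definitiontame}.

\begin{theorem}\label{theoremexpanding}
There exist $K>1$, a tame $K$-dilation $F:N\to N$, a uniform Riemannian metric $g$ on $N$, and numbers $1<\lambda_-\leq\lambda_+$ such that
\begin{equation}\label{rates}
\lambda_-|\xi|_g\leq|DF\,\xi|_g\leq\lambda_+|\xi|_g\qquad\text{for all }\xi\in TN,
\end{equation}
and such that the following hold.
\begin{itemize}
\item[(i)] $\lambda_+<\lambda_-^2$ and $\lambda_+<K^2$.
\item[(ii)] If $\F=\C$ and a small $\eps>0$ is given, one can take $\lambda_-=K^{1-\eps}$ and $\lambda_+=K^{3/2+\eps}$.
\end{itemize}
\end{theorem}

Here is the idea. The map $\delta_k$ stretches vertical curves by $k^2$ and horizontal curves by $k$. Suppose that between two applications of $\delta_k$ we could coil the vertical lines into horizontal helices. They would then be stretched by only $k^3=(k^2)^{3/2}$. We can do this inside a periodic family of tubes. The tubes can be made to carry all but about $1/k$ of the lines, and a small zigzag forces every line to cross the gaps between the tubes quickly. So the rate $k^3$ holds on average along each leaf of an invariant foliation, and a reparametrization of the leaves makes it hold pointwise.

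Shortening vertical curves by coiling them is a familiar device; compare \cite{AY}. Circle fibrations tangent or transverse to a contact structure are studied in \cite{Giroux}.

\begin{problem}
Is \eqref{lower} an equality for $n\geq3$? What is $b(X)$ in the quaternionic and octonionic cases?
\end{problem}

{\bf Outline.} Section \ref{sectionbackground} fixes notation and proves a reparametrization lemma. Section \ref{sectionproof} contains the proof of Theorem \ref{theoremexpanding}, from which Theorems \ref{theorempinching} and \ref{theoremholder} are deduced in Section \ref{sectionapplications}. The Appendix derives \eqref{lower} from Pansu's work.

\section{Background}\label{sectionbackground}

\subsection{ROSSONCTs}
Let $V=\F^{n-1}=\R^r$, with its standard real coordinates $x_1,\dots,x_r$. Let $\zz=\im\F$, with the basis $Z_1,\dots,Z_d$ of standard imaginary units. For $v,v'\in V$ put $[v,v']=\im\sum_j\bar v_jv_j'$. Then $N=V\times\zz$, with
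\[
(v,z)(v',z')=\big(v+v',\,z+z'+\tfrac12[v,v']\big),\qquad \delta_K(v,z)=(Kv,K^2z).
\]
For a suitable left-invariant metric $g_N$, the space $X$ is isometric to
\begin{equation}\label{model}
\big(N\times\R,\ dt^2+\delta_{e^t}^*g_N\big).
\end{equation}
The metric $d_c$ is proper and left-invariant, $\delta_K$ multiplies it by $K$, and $\HD(N,d_c)=\HD(\partial X)$. The set $\Gamma=\Z^r\times\frac12\Z^d$ is a cocompact lattice in $N$, and $\delta_k(\Gamma)\subset\Gamma$ for every integer $k\geq1$.

We identify every tangent space of $N$ with $V\oplus\zz$ by left translation and give it the Euclidean norm. Vectors in $V$ are called \emph{horizontal}, and $\theta$ denotes the projection onto $\zz$. In this frame $D\delta_K(v,z)=(Kv,K^2z)$. If $e:N\to V$ is smooth and $\Phi(p)=p\cdot(e(p),0)$, then for $\xi=(v,z)$,
\begin{equation}\label{derivative}
D\Phi\,\xi=\big(v+de(\xi),\ z+[v,e]-\tfrac12[e,de(\xi)]\big).
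\end{equation}

\subsection{Tame maps}

\begin{definition}\label{definitiontame}
A smooth function on $N$ is \emph{uniform} if it is bounded, and so is each of its iterated derivatives along left-invariant vector fields. A tensor field is uniform if its coefficients in the left-invariant frame are. For a Riemannian metric we also require the inverse to be bounded.

A diffeomorphism of $N$ is \emph{tame} if it is joined to the identity by an isotopy $\Phi_t(p)=p\cdot u_t(p)$, $t\in[0,1]$, where the coordinates of $u_t(p)$ are uniform jointly in $(t,p)$ and $\|D\Phi_t^{-1}\|$ is bounded. A \emph{tame $K$-dilation} is a map $\delta_K\circ\Phi$ with $\Phi$ tame.
\end{definition}

By the chain rule, the tame diffeomorphisms form a group, which is normalized by the dilations. So tame $K$- and $K'$-dilations compose to a tame $KK'$-dilation. All of these maps preserve the class of uniform tensor fields. The flow of a uniform vector field is a tame isotopy on bounded time intervals, because left translations reduce every estimate to one on a fixed ball.

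\begin{lemma}\label{lemmaaverage}
Let $Y$ be a nowhere vanishing uniform vector field with flow $\varphi_t$, and let $\lambda$ be a uniform function with $\inf\lambda>0$. Then there is a uniform function $\sigma:N\to[0,1]$ such that $R(p)=\varphi_{\sigma(p)}(p)$ is tame and
\[
DR\,Y(p)=\frac{\int_0^1\lambda(\varphi_sp)\,ds}{\lambda(Rp)}\;Y(Rp).
\]
The function $\sigma$ is invariant under every left translation that preserves $Y$ and $\lambda$.
\end{lemma}
\begin{proof}
Put $\ell_p(t)=\int_0^t\lambda(\varphi_sp)\,ds$, and define $\sigma(p)$ by $\ell_p(\sigma(p))=\int_0^1\ell_p(s)\,ds$. By the implicit function theorem, $\sigma$ is uniform. Since $\ell_{\varphi_tp}(s)=\ell_p(t+s)-\ell_p(t)$, we have
\[
\ell_p\big(t+\sigma(\varphi_tp)\big)=\int_0^1\ell_p(t+s)\,ds.
\]
Differentiating at $t=0$ gives $\lambda(Rp)(1+Y\sigma(p))=\ell_p(1)$, which is the stated formula. In particular $1+\tau Y\sigma$ has a positive lower bound, uniformly for $\tau\in[0,1]$. So $p\mapsto\varphi_{\tau\sigma(p)}(p)$ is bijective on each orbit, and its derivative $D\varphi_{\tau\sigma(p)}\circ(I+\tau\,Y\otimes d\sigma)$ has bounded inverse. This is the required isotopy.
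\end{proof}

\section{Proof of Theorem \ref{theoremexpanding}}\label{sectionproof}

Fix $Z\in\{Z_1,\dots,Z_d\}$. From now on $z$ denotes the corresponding real coordinate on $N$, and $\zz'\subset\zz$ is the orthogonal complement of $Z$. If $\F=\C$, then $\zz'=0$ and we regard $\theta$ as real-valued.

Call a function \emph{periodic} if it is invariant under left translation by $\Gamma$ and by $\zz'$. Call a diffeomorphism periodic if it is smoothly isotopic to the identity through diffeomorphisms commuting with these translations. Since $\Gamma\backslash N$ is compact, periodic diffeomorphisms are tame.

For each integer $k\geq1$ we construct three periodic diffeomorphisms $G$, $S$, and $W$. The first makes the vertical lines almost horizontal inside a family of tubes.

\begin{lemma}\label{lemmatwist}
There is a smooth $1$-periodic function $\omega:\R\to[0,1]$, vanishing near $0$, with the following property. For each $k$, put
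\[
\rho=\frac1k+\sum_{i=1}^r\omega(x_i).
\]
Then there is a periodic diffeomorphism $G$ with $\|DG\|,\|DG^{-1}\|\lesssim1$ such that $\theta(DG_p\,Z)=c(p)Z$, where $c\asymp\rho$.
\end{lemma}
\begin{proof}
Let $E_1=(1,0,\dots,0)$ and $E_2=(Z,0,\dots,0)$ in $\F^{n-1}$. Let $x,y$ be the corresponding real coordinates, and put $\zeta=x+iy$. Since $[E_1,E_2]=Z$, the left-invariant fields $E_1,E_2,Z$ span a foliation of $N$. All differential forms in this proof are forms along its leaves. Along the leaves $\theta=\vartheta Z$ for a real form $\vartheta$, the coframe dual to $E_1,E_2,Z$ is $dx,dy,\vartheta$, and $d\vartheta=-dx\wedge dy$.

For $\nu$ a positive multiple of $4\pi$, consider the theta function
\[
f(p)=\sum_{\gamma\in\Gamma/(\Gamma\cap\zz)}f_0(\gamma p),\qquad f_0=\exp\big(-\nu(iz+|v|^2/4)\big).
\]
It is smooth and periodic. Since $E_1z=-y/2$ and $E_2z=x/2$, we have $(E_1+iE_2)f=0$ and $Zf=-i\nu f$. Fix $\nu$ so large that $|f|>1/2$ on $\{v=0\}$; this is possible because the term $\gamma=1$ dominates there. Fix $\iota\in(0,1/4)$ such that $|f|\geq1/2$ whenever all $x_i$ are within $2\iota$ of $\Z$. Choose $\omega$ equal to $0$ on $[-\iota,\iota]$ and to $1$ on $[2\iota,1-2\iota]$.

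Let $\beta=\re(f\,d\zeta)$. The equations for $f$ give $d\beta=\nu\,\vartheta\wedge\im(f\,d\zeta)$. Hence for a function $a$ and a constant $t$, the form $\alpha=a\vartheta+t\beta$ satisfies
\begin{equation}\label{contact}
\alpha\wedge d\alpha=-\big(a^2+t^2\nu|f|^2\big)\,\vartheta\wedge dx\wedge dy+t\,\beta\wedge da\wedge\vartheta.
\end{equation}
Fix a smooth nondecreasing function $\chi$ on $[0,\infty)$ that is the identity near $0$ and equals $1$ on $[1,\infty)$. For a constant $\tau>0$, consider the two consecutive paths of forms
\[
\tau\vartheta+t\beta\quad(0\leq t\leq1),\qquad\tau\big(1-s+s\chi(\rho)\big)\vartheta+\beta\quad(0\leq s\leq1).
\]
The first consists of contact forms, by \eqref{contact}. On the second, at points where $\rho\geq1$ we have $a=\tau$ and $da=0$. At points where $\rho<1$ we have $|f|\geq1/2$ and $|da|\lesssim\tau$. So for a small fixed $\tau$ the second path also consists of contact forms. This remains true if the term $1/k$ in $\rho$ is replaced by any parameter in the compact interval $[0,1]$.

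Now apply Gray's stability argument \cite[Theorem 2.2.2]{Geiges} on each leaf. Given a path of contact forms $\alpha_t$, there is a unique vector field $U_t\in\ker\alpha_t$ such that $d\alpha_t(U_t,\cdot)=-\dot\alpha_t$ on $\ker\alpha_t$. Its flow pulls $\alpha_t$ back to a positive multiple of $\alpha_0$. By uniqueness, $U_t$ is smooth on $N$, is invariant under $\Gamma$ and $\zz'$, and depends smoothly on the parameter. Let $G$ be the inverse of the resulting periodic diffeomorphism. It preserves the leaves, and
\[
G^*\vartheta=h\cdot\big(\tau\chi(\rho)\vartheta+\beta\big)
\]
for a positive function $h$. By compactness of $\Gamma\backslash N\times[0,1]$, we have $h\asymp1$ and $\|DG^{\pm1}\|\lesssim1$. Since $\beta(Z)=0$, we get $c=h\tau\chi(\rho)\asymp\rho$.
\end{proof}

The second diffeomorphism sends most vertical lines into the tubes, and its inverse is uniformly Lipschitz.

\begin{lemma}\label{lemmastretch}
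For each $k$ there exist a periodic diffeomorphism $S$ and a smooth $1$-periodic function $\omega_k:\R\to[0,1]$ such that
\begin{itemize}
\item[(i)] $DS\,Z=Z$ and $\|DS^{-1}\|\lesssim1$;
\item[(ii)] $|DS_p\,v|\lesssim k\,\rho(Sp)\,|v|$ for all horizontal $v$;
\item[(iii)] $\rho\circ S=\frac1k+\sum_i\omega_k(x_i)$ and $\int_0^1\omega_k\lesssim1/k$.
\end{itemize}
\end{lemma}
\begin{proof}
Put
\[
\kappa(s)=a_k\int_0^s\frac{dt}{1+k\omega(t)},
\]
where $a_k$ is chosen so that $\kappa(1)=1$. Since $\omega$ vanishes on an interval, $1\leq a_k\lesssim1$. Let $\psi=\kappa^{-1}$ and $\omega_k=\omega\circ\psi$. Then
\[
\kappa'\lesssim1,\qquad\psi'\leq1+k\omega_k,\qquad\int_0^1\omega_k=\int_0^1\omega\kappa'\leq a_k/k.
\]
Define $S(p)=p\cdot(e(p),0)$, where $e=(\psi(x_i)-x_i)_{i=1}^r$. The coordinates of $e$ are periodic and at most $1$ in absolute value. The map $S$ covers the diffeomorphism $\psi\times\dots\times\psi$ of $V$ and commutes with the center, so it is a diffeomorphism. The same holds with $te$ in place of $e$ for $0\leq t\leq1$, so $S$ is periodic. Its inverse has the same form, with $\kappa$ in place of $\psi$. All assertions now follow from \eqref{derivative}.
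\end{proof}

The third diffeomorphism is built from a zigzag function. Call a $C^1$ curve $p:[0,1]\to N$ \emph{$\eta$-vertical} if $p'(s)=Z+w(s)$, where $w(s)$ is horizontal and $|w(s)|\leq\eta$.

\begin{lemma}\label{lemmazigzag}
There exist $C,\eta_0>0$ and, for each $k$, a smooth periodic function $u$ with $|u|,|du|\leq C$ such that the following holds. For every $\eta_0$-vertical curve $p$, the interval $[0,1]$ is the union of a set of measure at most $C/k$ and at most $C$ intervals, on each of which $Zu(p(s))$ is identically $1$ or identically $-1$.
\end{lemma}
\begin{proof}
Let $\phi^\pm=|v|^2\pm z$ and $\phi_\gamma^\pm(p)=\phi^\pm(\gamma p)$, and put
\[
u_0=\min_{\gamma\in\Gamma}\max(\phi_\gamma^+,\phi_\gamma^-).
\]
On any compact set the minimum can be restricted to finitely many $\gamma$. Thus $u_0$ is periodic and Lipschitz. Let $u(p)=\int u_0(pq)\,d\mu(q)$, where $\mu$ is a smooth probability measure supported in the Riemannian ball of radius $1/k$ about the identity. Then $u$ is smooth and periodic, and $|u|,|du|\lesssim1$.

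By periodicity we may assume that the curve and its $2$-neighborhood lie in a fixed compact set. Let $\Gamma_0\subset\Gamma$ be the corresponding finite set, and consider the differences $\phi_\gamma^+-\phi_{\gamma'}^-$ with $\gamma,\gamma'\in\Gamma_0$. Suppose that none of them vanishes at some point. Near that point $u_0$ is a continuous selection from functions $\phi_\gamma^\pm$ that all have the same sign, so $Zu_0$ is constant and equal to $\pm1$. Since $Z$ is central, it follows that $Zu=\pm1$ wherever all the differences exceed $C'/k$ in absolute value, for a suitable constant $C'$.

Each difference has derivative $2$ in the direction $Z$. If $\eta_0$ is small, it therefore has derivative at least $1$ along the curve. So its absolute value is at most $C'/k$ only on one interval, of length at most $2C'/k$. Removing these finitely many intervals proves the lemma.
\end{proof}

Let $\mathbf 1=(1,\dots,1)\in\R^r$, and for small $\eta>0$ put $W(p)=p\cdot(\eta u(p)\mathbf 1,0)$. By \eqref{derivative},
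\begin{equation}\label{DW}
\|DW-I\|\lesssim\eta,\qquad DW\,Z=Z+\eta(Zu)\mathbf 1.
\end{equation}
So $W$ is a proper local diffeomorphism of $N$, hence a diffeomorphism. Letting $\eta$ decrease to $0$ shows that it is periodic. Define
\[
\Theta=G\circ S\circ\delta_k\circ W,\qquad\tilde\rho=\rho\circ S\circ\delta_k\circ W.
\]
Then $\Theta$ is a tame $k$-dilation, and $\tilde\rho$ is a smooth periodic function with $1/k\leq\tilde\rho\lesssim1$.

\begin{proposition}\label{propositiontheta}
For a sufficiently small $\eta>0$, independent of $k$, the following hold.
\begin{itemize}
\item[(i)] $\|D\Theta^{-1}\|\lesssim1/k$.
\item[(ii)] $\int_0^1\tilde\rho(p(s))\,ds\lesssim1/k$ for every $\eta^2$-vertical curve $p$.
\item[(iii)] $|\theta(D\Theta\,Z)|\lesssim k^2\tilde\rho$, and $D\Theta$ is multiplication by $k^2$ on $\zz'$.
\item[(iv)] Suppose that $\F=\C$. Let $v,w$ be horizontal with $|w|\leq\eta^2$, and put $\xi=D\Theta(Z+w)$. Then
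\[
|\xi|\lesssim k^2,\qquad\theta(\xi)\asymp k^2\tilde\rho,\qquad\dist(D\Theta\,v,\R\xi)\lesssim k^2\tilde\rho\,|v|.
\]
\end{itemize}
\end{proposition}
\begin{proof}
Part (i) holds because $G^{-1}$, $S^{-1}$, and $W^{-1}$ have derivatives $\lesssim1$.

For (iv), note that by \eqref{DW} we have $DW(Z+w)=\mu(Z+w_1)$, where $\mu\in[1/2,2]$ and $w_1$ is horizontal with $|w_1|\lesssim\eta$. The dilation sends this vector to $\mu k^2(Z+w_1/k)$. By Lemma \ref{lemmastretch}, $S$ sends that to $\mu k^2(Z+\xi_1)$ with $|\xi_1|\lesssim\eta\tilde\rho$. So Lemma \ref{lemmatwist} gives $|\xi|\lesssim k^2$ and
\[
\theta(\xi)=\mu k^2\big(c+O(\eta\tilde\rho)\big),\qquad c\asymp\tilde\rho.
\]
None of these constants depends on $\eta$, so $\theta(\xi)\asymp k^2\tilde\rho$ when $\eta$ is small. Next, modulo $DW(Z+w)$, the vector $DW\,v$ equals a horizontal vector $v_1$ with $|v_1|\lesssim|v|$. So modulo $\xi$, the vector $D\Theta\,v$ equals $DG\,DS(kv_1)$, whose norm is $\lesssim k^2\tilde\rho\,|v|$.

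When $w=0$, the computation of $\theta(\xi)$ is valid for every $\F$, by the second formula in \eqref{DW}. This gives the first assertion of (iii). The second holds because $G$, $S$, and $W$ commute with $\zz'$.

For (ii), let $y_i(s)=x_i(p(s))+\eta u(p(s))$, so that
\[
\tilde\rho(p(s))=\frac1k+\sum_i\omega_k(ky_i(s)).
\]
Let $J$ be one of the intervals of Lemma \ref{lemmazigzag}. On $J$ we have $y_i'=\pm\eta+O(\eta^2)$. Fix $\eta$ so small that $\eta/2\leq|y_i'|\leq2\eta$ there. Then $ky_i$ is monotone on $J$, and its range is covered by at most $2\eta k+1$ unit intervals. Hence
\[
\int_J\omega_k(ky_i(s))\,ds\leq\frac{2}{\eta k}\,(2\eta k+1)\int_0^1\omega_k\lesssim\frac1k.
\]
There are boundedly many intervals $J$, and the rest of $[0,1]$ has measure $\lesssim1/k$.
\end{proof}

\subsection{Completion of the proof assuming $\F=\C$}
We prove part (ii) of Theorem \ref{theoremexpanding}. Let $m\geq1$ be a constant to be chosen, and put
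\[
F_0=\delta_{mk}\circ\Theta.
\]
This is a tame $mk^2$-dilation. Until $m$ is fixed, implied constants do not depend on it.

Let $p\in N$, and let $w$ be horizontal with $|w|\leq\eta^2$. By Proposition \ref{propositiontheta}(iv), we can write $DF_0(Z+w)=\lambda\cdot(Z+w')$ at $p$, with $w'$ horizontal and
\begin{equation}\label{cone}
\lambda\asymp m^2k^4\tilde\rho\geq m^2k^3,\qquad|w'|\lesssim\frac1{mk\tilde\rho}\leq\frac1m.
\end{equation}
Let $\pr_w$ be the projection onto $V$ along $Z+w$, so that $\pr_w(v+tZ)=v-tw$. The map induced by $DF_0$ between the quotients by the lines $\R(Z+w)$ and $\R(Z+w')$ is
\[
P=\pr_{w'}\circ DF_0|_V,\qquad\text{with inverse}\qquad P^{-1}=\pr_w\circ DF_0^{-1}|_V.
\]
By \eqref{cone},
\[
\|\pr_{w'}\circ D\delta_{mk}\|\leq mk+m^2k^2|w'|\lesssim mk/\tilde\rho.
\]
The map $\pr_{w'}\circ D\delta_{mk}$ kills $D\Theta(Z+w)$. So the last estimate of Proposition \ref{propositiontheta}(iv) bounds $P$, while Proposition \ref{propositiontheta}(i) bounds $P^{-1}$:
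\begin{equation}\label{transverse}
\|P\|\lesssim mk^3,\qquad\|P^{-1}\|\lesssim\|DF_0^{-1}\|\lesssim\frac1{mk^2}.
\end{equation}
The derivative of the map $\mathcal G_p:w\mapsto w'$ is $P/\lambda$, which has norm $\lesssim1/m$. We now fix $m$, independently of $k$, so that $\|DF_0^{-1}\|\leq1$ and each $\mathcal G_p$ is a $\frac12$-contraction of the ball $\{|w|\leq\eta^2\}$ into itself.

\begin{claim}
There is a uniform vector field $Y=Z+w$, with $w$ horizontal and $|w|\leq\eta^2$, such that $DF_0\,Y(p)=\lambda(p)Y(F_0p)$ for a uniform function $\lambda$.
\end{claim}
\noindent\emph{Proof.}
We use the graph transform, as in \cite{HPS}. Put $w_0=0$ and $w_{j+1}(F_0p)=\mathcal G_p(w_j(p))$. This sequence converges uniformly to an invariant section $w$.

Let $\nabla$ be the connection for which left-invariant fields are parallel. All derivatives of $DF_0^{-1}$ and of $(p,w)\mapsto\mathcal G_p(w)$ are bounded, by constants that may depend on $k$. Since $\|DF_0^{-1}\|\leq1$, the chain rule gives
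\[
\|\nabla^lw_{j+1}\|_\infty\leq\tfrac12\|\nabla^lw_j\|_\infty+Q_l\big(\|\nabla w_j\|_\infty,\dots,\|\nabla^{l-1}w_j\|_\infty\big),
\]
where $Q_l$ is a polynomial independent of $j$. By induction on $l$, the norms $\|\nabla^lw_j\|_\infty$ are bounded in $j$. So $w$ is uniform, and so is $\lambda=\theta(DF_0\,Y)$.\hfill$\triangleleft$

\medskip
Let $\varphi_t$ be the flow of $Y$. Its orbit segments of duration $1$ are $\eta^2$-vertical. By \eqref{cone}, \eqref{transverse}, and Proposition \ref{propositiontheta}(ii), there is an integer $C$ independent of $k$ such that
\begin{equation}\label{summary}
\lambda\geq\frac{k^3}{C},\qquad\int_0^1\lambda(\varphi_sp)\,ds\leq Ck^3,\qquad\frac{k^2}{C}|v|\leq|Pv|\leq Ck^3|v|.
\end{equation}
Write $DF_0^j\,Y=\lambda_j\cdot Y\circ F_0^j$, and put $\ell_j(p)=\int_0^1\lambda_j(\varphi_sp)\,ds$. This is the duration of the image under $F_0^j$ of an orbit segment of duration $1$. By \eqref{summary}, the image of such a segment under $F_0$ is covered by $Ck^3$ segments of duration $1$. Hence
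\[
(k^3/C)^j\leq\ell_j\leq(Ck^3)^j.
\]

Apply Lemma \ref{lemmaaverage} to $Y$ and $\lambda_j$, and let $F=F_0^j\circ R$. This is a tame $K$-dilation with $K=(mk^2)^j$, and
\[
DF\,Y(p)=\ell_j(p)\,Y(Fp).
\]
Modulo $Y$, the derivative of $R$ at $p$ agrees with that of the time-$\sigma(p)$ map of the flow. Since $0\leq\sigma\leq1$, the map induced on the quotient by $Y$ and its inverse have norms at most some $B_k\geq1$, which does not depend on $j$. So the map $\tilde P$ induced by $DF$ satisfies
\[
B_k^{-1}(k^2/C)^j|v|\leq|\tilde Pv|\leq B_k(Ck^3)^j|v|.
\]
For $\tau>0$, consider the uniform metric $g=|\pr_w(\cdot)|^2+\tau^2\theta^2$. In the orthonormal coordinates $(\pr_w,\tau\theta)$,
\[
DF=\begin{pmatrix}\tilde P&0\\ \tau\,\theta\circ DF|_V&\ell_j\end{pmatrix}.
\]
For fixed $k$ and $j$ the derivative $DF$ is bounded, so the lower left block tends to zero uniformly as $\tau\to0$. Thus for small $\tau$,
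\[
(2B_k)^{-1}(k^2/C)^j|\xi|_g\leq|DF\,\xi|_g\leq2B_k(Ck^3)^j|\xi|_g.
\]
Given $\eps>0$, first choose $k$ so that $k^2/C>(mk^2)^{1-\eps}$ and $Ck^3<(mk^2)^{3/2+\eps}$. Then choose $j$ large enough to absorb $2B_k$, and finally choose $\tau$. This proves Theorem \ref{theoremexpanding}(ii).

\subsection{Completion of the proof for arbitrary $\F$}
We prove part (i) by treating the central directions one at a time. For a tame diffeomorphism $\Phi$, let $c_\Phi:\zz\to\zz$ be the vertical diagonal block of $D\Phi$, and let $a_\Phi:V\to V$ be the horizontal diagonal block of $D\Phi^{-1}$.

Fix $i$, and construct $\Theta$ and $\tilde\rho$ with $Z=Z_i$. Let $R$ be given by Lemma \ref{lemmaaverage} for $Y=Z_i$ and $\lambda=\tilde\rho$, and put
\[
\Phi_i=\delta_k^{-1}\circ\Theta\circ R.
\]
This diffeomorphism is tame. The map $R$ covers the identity of $V$ and commutes with $\zz'$. So Proposition \ref{propositiontheta}(i)--(iii) shows that $\|a_{\Phi_i}\|\lesssim1$, that $c_{\Phi_i}$ is the identity on $\zz'$, and that
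\[
|c_{\Phi_i}(p)Z_i|\lesssim\tilde\rho(Rp)\cdot\frac{\int_0^1\tilde\rho\big(p\cdot(0,sZ_i)\big)\,ds}{\tilde\rho(Rp)}\lesssim\frac1k.
\]
Thus $c_{\Phi_i}$ is everywhere within $O(1/k)$ of the orthogonal projection that kills $Z_i$. The product of these $d$ projections is zero, so
\begin{equation}\label{product}
\|c_{\Phi_d}(p_d)\cdots c_{\Phi_1}(p_1)\|\lesssim1/k\qquad\text{for all }p_1,\dots,p_d\in N.
\end{equation}

For $l>1$, let $g$ be the left-invariant metric obtained by multiplying the lengths of horizontal vectors by $\sqrt l$. In the operator norm of $g$, block by block,
\[
D(\delta_l\Phi_i)=l^2\big(0\oplus c_{\Phi_i}+O_k(l^{-1/2})\big),\qquad
D(\delta_l\Phi_i)^{-1}=l^{-1}\big(a_{\Phi_i}\oplus0+O_k(l^{-1/2})\big).
\]
Let $F=(\delta_l\Phi_d)\circ\dots\circ(\delta_l\Phi_1)$, a tame $K$-dilation with $K=l^d$. By \eqref{product}, there is $C\geq1$ independent of $k$ such that for all $l$ sufficiently large in terms of $k$,
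\[
\|DF\|_g\leq CK^2/k,\qquad\|DF^{-1}\|_g\leq C/K.
\]
Choose $k>C^3$ and then $l$ large. The numbers $\lambda_-=K/C$ and $\lambda_+=CK^2/k$ satisfy \eqref{rates} and $\lambda_+<\lambda_-^2\leq K^2$. This completes the proof of Theorem \ref{theoremexpanding}.

\section{Applications to H\"older equivalence and pinching}\label{sectionapplications}

In this section $F=\delta_K\circ\Phi$ is a tame $K$-dilation with $K>1$, and $g$ is a uniform metric satisfying \eqref{rates} with $\lambda_->1$. Implied constants may now depend on $F$ and $g$. The first result is a quantitative form of Shub's conjugacy theorem \cite{Shub}.

\begin{proposition}\label{propositionconjugacy}
There is a homeomorphism $h:N\to N$ with $h\circ F=\delta_K\circ h$, such that
\[
d_c(hp,hq)\lesssim\dist_g(p,q)^{\log K/\log\lambda_+}\qquad\text{whenever }\dist_g(p,q)\leq1.
\]
\end{proposition}
\begin{proof}
Put $h_j=\delta_K^{-j}F^j$. Since $\Phi$ moves points a bounded distance,
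\[
d_c(h_{j+1}p,h_jp)=K^{-j}d_c(\Phi F^jp,F^jp)\lesssim K^{-j}.
\]
So $h_j$ converges uniformly to a continuous map $h$ at bounded distance from the identity, and $hF=\delta_Kh$. Choose $A>1$ such that $\dist_g(p,q)\geq A$ implies $d_c(hp,hq)\geq1$.

For $p\neq q$, let $j=j(p,q)\in\Z$ be the least integer with $\dist_g(F^jp,F^jq)\geq A$. It exists by \eqref{rates}, and this distance is at most $\lambda_+A$. Hence
\begin{equation}\label{scale}
d_c(hp,hq)=K^{-j}d_c(hF^jp,hF^jq)\asymp K^{-j}.
\end{equation}
In particular $h$ is injective. It is also proper, so it is a homeomorphism by invariance of domain. If $\dist_g(p,q)\leq1$, then $j>0$ and $\dist_g(p,q)\geq A\lambda_+^{-j}$. With \eqref{scale}, this gives the H\"older estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremholder}]
The metric $g$ is locally bi-Lipschitz to the Euclidean metric on $N=\R^{r+d}$. So $\alpha(N)\geq\log K/\log\lambda_+$. This exceeds $1/2$ in Theorem \ref{theoremexpanding}(i), and equals $(3/2+\eps)^{-1}$ in Theorem \ref{theoremexpanding}(ii). The upper bound $2/3$ in dimension three is Gromov's \cite{Gromov96}.
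\end{proof}

To get a pinched manifold, we interpolate slowly between $g$ and $F^*g$ and then enlarge the horospheres. Making the horospheres almost flat to control the curvature is standard; compare \cite{BK}.

\begin{proposition}\label{propositionmetric}
Let $b_0=\log\lambda_+/\log\lambda_-$ and $\eps>0$. There is a smooth metric on $X$, bi-Lipschitz equivalent to the symmetric one, with $-(b_0+\eps)^2\leq\sec\leq-1$, whose boundary has Hausdorff dimension at most
\[
\frac{\log K}{\log\lambda_-}\HD(\partial X)+\eps.
\]
\end{proposition}
\begin{proof}
Fix a small $\eta>0$. Replacing $F$ by a power changes neither $b_0$ nor $\log K/\log\lambda_-$, so we may assume that $T=\log\lambda_-$ is as large as we like. Then there is a smooth function $\sigma:[0,T]\to[0,T]$, equal to $0$ near $0$ and to $T$ near $T$, with
\[
0\leq\sigma'\leq1+\eta,\qquad|\sigma''|\leq\eta.
\]
Write $F^*g=g(e^{2TB}\cdot,\cdot)$, where $B$ is a $g$-symmetric endomorphism field. It is uniform, and by \eqref{rates} its eigenvalues lie in $[1,b_0]$. Define
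\[
g_t=g\big(e^{2tI+2\sigma(t)(B-I)}\,\cdot\,,\,\cdot\,\big)\qquad(0\leq t\leq T).
\]
Then $g_t=e^{2t}g$ near $t=0$, and $g_t=e^{2(t-T)}F^*g$ near $t=T$. So the rule $g_{t+T}=F^*g_t$ extends $g_t$ smoothly to all $t\in\R$. For a constant $L\geq1$, let
\[
M=\big(N\times\R,\ dt^2+L^2g_t\big).
\]
The map $\tau_M(p,t)=(Fp,t-T)$ is an isometry of $M$.

\emph{Curvature.} It suffices to consider $0\leq t\leq T$. The shape operator of the slice $N\times\{t\}$ is
\[
A_t=I+\sigma'(t)(B-I).
\]
Its eigenvalues $a_i$ lie in $[1,(1+\eta)b_0]$, and $\|\partial_tA_t\|\leq\eta b_0$. Neither $A_t$ nor the Levi-Civita connection of the slice depends on $L$. Since all the data are uniform, the intrinsic curvature of the slice has norm $O(L^{-2})$ in $M$. Likewise, the covariant derivative of $A_t$ along the slice has norm $O(L^{-1})$.

Let $(e_i)$ be an orthonormal eigenbasis of $A_t$ at a point. We apply the Gauss and Codazzi equations and the Riccati equation $R(\cdot,\partial_t)\partial_t=-\partial_tA_t-A_t^2$. They show that the curvature operator of $M$ is within $\eta b_0+O(L^{-1})$ of the diagonal operator
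\[
e_i\wedge e_j\mapsto-a_ia_j\,e_i\wedge e_j,\qquad e_i\wedge\partial_t\mapsto-a_i^2\,e_i\wedge\partial_t.
\]
So for $L$ large,
\begin{equation}\label{curvature}
-(1+\eta)^2b_0^2-2\eta b_0\leq\sec_M\leq-1+2\eta b_0.
\end{equation}

\emph{Comparison with $X$.} In the model \eqref{model}, the map $\tau_X(p,t)=(\delta_Kp,t-\log K)$ is an isometry. Let $\Phi_s$ be a tame isotopy from the identity to $\Phi$, stationary near $s=0$ and $s=1$. Put
\[
H(p,t)=\Big(\Phi_{t/T}(p),\ \frac{t\log K}{T}\Big)\qquad(0\leq t\leq T).
\]
This is a diffeomorphism between fundamental slabs for $\tau_M$ and $\tau_X$, and both $DH$ and $DH^{-1}$ are bounded. At $t=T$ we have $\tau_XH=H\tau_M$. So $H$ extends equivariantly to a bi-Lipschitz diffeomorphism $M\to X$. In particular $M$ is complete.

\emph{The boundary.} The lines $\{p\}\times\R$ are geodesics of $M$ with a common endpoint as $t\to-\infty$, and the slices are the horospheres about that point. The other endpoints identify the rest of $\partial M$ with $N$. In pinched negative curvature, horospherical and ambient distances are comparable on bounded scales \cite{HI}. So a visual metric with parameter $e$ is locally comparable on $N$ to $e^{-t(p,q)}$, where $t(p,q)$ is the height at which the two lines are at horospherical distance $1$. We have $t(p,q)=j(p,q)T+O(1)$. By \eqref{scale},
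\[
e^{-t(p,q)}\asymp d_c(hp,hq)^{T/\log K}.
\]

Finally, multiply distances in $M$ by $s=(1-2\eta b_0)^{1/2}$. By \eqref{curvature} the curvature becomes at most $-1$, and the boundary then has dimension $\HD(\partial X)\log K/(sT)$. For $\eta$ small, pushing this metric forward by $H$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorempinching}]
Theorem \ref{theoremexpanding}(i) gives $b_0<2$. If $\F=\C$, then Theorem \ref{theoremexpanding}(ii) makes $b_0$ arbitrarily close to $3/2$ and $\log K/\log\lambda_-$ arbitrarily close to $1$. Now apply Proposition \ref{propositionmetric}.
\end{proof}

\begin{remark}
The proof bounds all eigenvalues of the curvature operator, so the metrics of Theorem \ref{theorempinching} are pinched in this stronger sense too.
\end{remark}

\appendix
\section{The lower bound for the pinching}

No novelty is claimed here. The $L^p$-cohomology $H^{j,p}(M)$ is the space of closed $L^p$ forms of degree $j$, modulo differentials of $L^p$ forms. We use two known facts.
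\begin{itemize}
\item[(I)] For complete simply connected manifolds of pinched negative curvature, $H^{j,p}$ is a quasi-isometry invariant \cite[\S8]{Gromov93}; see also \cite{Pansu08}.
\item[(II)] If such a manifold $M$ has dimension $D$ and satisfies $-b^2\leq\sec\leq-1$, then $H^{j,p}(M)=0$ for $j\geq2$ and $1<p<1+\frac{D-j-1}{jb}$ \cite[Th\'eor\`eme A]{Pansu08}.
\end{itemize}

\begin{proof}[Proof of \eqref{lower}]
In the ball model of $X=\HH_\C^n$, the closed form $\Omega=d\zeta_1\wedge\dots\wedge d\zeta_n$ has pointwise norm $\asymp(1-|\zeta|^2)^{(n+1)/2}$. The volume density is $\asymp(1-|\zeta|^2)^{-n-1}$. So $\Omega\in L^p$ for all $p>2n/(n+1)$.

Let $2n/(n+1)<p\leq2$. Then $\bar\Omega$ lies in the dual space $L^{p'}$. If $\Omega=d\beta$ with $\beta\in L^p$, then Stokes' theorem with cutoff functions gives $\int\Omega\wedge\bar\Omega=0$, which is false. So $H^{n,p}(X)\neq0$.

Now let $M$ be complete, simply connected, and quasi-isometric to $X$, with $-b^2\leq\sec\leq-1$. Its boundary sphere is homeomorphic to $\partial X$, so $\dim M=2n$. By (I) and (II),
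\[
1+\frac{n-1}{nb}\leq\frac{2n}{n+1},
\]
which says that $b\geq(n+1)/n$.
\end{proof}

\end{document}
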